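# Null controllability of the planar heat equation with continuous coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $\rho\,\partial_t y-\operatorname{div}(A\nabla y)=1_\omega h$ on a bounded $C^1$ planar domain is null controllable from every nonempty open set, in every time, when $A(x)$ is merely continuous and $\rho(x)$ is merely measurable. The result also covers measurable $A$ of small local oscillation. In dimension three or more it is false even for Hölder continuous $A$. The proof goes through a Logvinenko–Sereda type inequality for band-limited functions and uses no Carleman estimate.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded connected domain and let $\omega\subset\Omega$ be open and nonempty. Let $A(x)$ be a real symmetric matrix and $\rho(x)$ a scalar, both measurable, with

$$\kappa^{-1}I\le A\le\kappa I,\qquad \kappa^{-1}\le\rho\le\kappa. \tag{1}$$

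Consider, with Dirichlet or Neumann boundary conditions,

$$\rho\,\partial_t y-\operatorname{div}(A\nabla y)=1_\omega h,\qquad y(0)=y_0. \tag{2}$$

The equation is *null controllable in time $T$* if for every $y_0\in L^2(\Omega)$ some $h\in L^2((0,T)\times\omega)$ gives $y(T)=0$.

### Previous results

The regularity needed for null controllability depends on the dimension.

* For $d=1$, condition (1) suffices, by Alessandrini and Escauriaza [AE].
* In every dimension, Lipschitz coefficients suffice [LR, FI, IY]. The extensions to measurable control sets [BM] and singular potentials [LT] keep the Lipschitz hypothesis. The known non-Lipschitz cases have special structure, such as jumps across smooth interfaces [LRR, LRL] or stratification [BDL].
* For $d\ge3$, Filonov [F] constructed a matrix $A$, Hölder continuous of every order below one, with a compactly supported eigenfunction. Null controllability then fails whenever $\omega$ misses its support.

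This leaves dimension two. To my knowledge the question was open there even for Hölder continuous $A$ and $\rho=1$. The method of [LR, AE] adds a variable, which produces a three-dimensional elliptic equation. Unique continuation fails in general for such equations with Hölder coefficients [M].

Similarly, control costs that are uniform for rapidly oscillating coefficients were known for $d=1$ [LZ, AE, BT]. See also [HZ, §2] for the uniform results available in one and several dimensions.

### New results

Let $H=-\rho^{-1}\operatorname{div}(A\nabla)$, a nonnegative self-adjoint operator in $L^2(\Omega,\rho\,dx)$. Write $\|\cdot\|$ for the norm of this space and $\|u\|_O=\|1_Ou\|$. Let $\mathcal E_\lambda$ be the span of the eigenfunctions with eigenvalue at most $\lambda$.

Say that $A$ has *oscillation at most $\eta$ at scale $r_0$* if for each $x_0\in\overline\Omega$ there is a constant positive matrix $A_0$ such that

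$$(1-\eta)A_0\le A\le(1+\eta)A_0\quad\text{a.e. in }\Omega\cap B(x_0,r_0).$$

A matrix continuous on $\overline\Omega$ satisfies this for every $\eta>0$, once $r_0$ is small.

**Theorem 1.** *For every $\theta\in(3/4,1)$ there is $\eta=\eta(\theta)>0$ with the following property. Let $\Omega\subset\mathbb R^2$ be a bounded connected $C^1$ domain. Assume (1), and assume that $A$ has oscillation at most $\eta$ at scale $r_0$. Then*

$$\|u\|\le e^{C\lambda^\theta}\|u\|_\omega\qquad(u\in\mathcal E_\lambda,\ \lambda\ge1), \tag{3}$$

*where $C$ depends only on $\theta,\Omega,\omega,\kappa,r_0$.*

The abstract Lebeau–Robbiano theorem ([BPS, Theorem 2.1]; see [NTTV] for explicit constants) states that (3) with $\theta<1$ implies

$$\|e^{-TH}u\|^2\le \exp\big(C'T^{-\theta/(1-\theta)}\big)\int_0^T\|e^{-tH}u\|_\omega^2\,dt$$

for all $u\in L^2(\Omega)$ and $0<T\le1$, with $C'=C'(C,\theta)$. Duality gives the following.

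**Corollary 2.** *Under the hypotheses of Theorem 1, equation (2) is null controllable in every time $T>0$. For $T\le1$ the cost is at most $\exp(CT^{-\theta/(1-\theta)})$. In particular, this holds for every $A\in C(\overline\Omega)$ and every measurable $\rho$ satisfying (1), with cost $\exp(C_\varepsilon T^{-3-\varepsilon})$ for every $\varepsilon>0$.*

The cost is therefore uniform for coefficients $A(x/\epsilon)$, $\rho(x/\epsilon)$, periodic or not, provided $A$ has small contrast. For the density alone there is a short argument in all dimensions.

**Theorem 3.** *Let $d$ be arbitrary, $\Omega$ smooth and $A=I$, with Dirichlet conditions. For every measurable $\rho$ satisfying (1),*

$$\|u\|\le \exp(C\lambda^{2/3}\log\lambda)\,\|u\|_\omega\qquad(u\in\mathcal E_\lambda,\ \lambda\ge2),$$

*with $C=C(\Omega,\omega,\kappa)$. Hence (2) is null controllable in every time, uniformly in $\rho$.*

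I do not settle the planar problem for measurable $A$ of large local contrast, and I do not claim that the exponents are optimal.

### Method

Our scheme resembles that of Egidi and Veselić [EV]. They use a complex-analytic uncertainty principle for band-limited functions in place of a Carleman estimate, treat boundary conditions by reflection, and then apply [BPS]. Their uncertainty principle, the Logvinenko–Sereda–Kovrijkine theorem, rests on analyticity in $x$. Ours rests on quasiconformality in $x$ and analyticity in the spectral parameter.

Section 2 solves the elliptic equation under large *real* perturbations. It uses the Bers–Nirenberg similarity principle and a fixed point construction in the spirit of [AP]. The special role of real potentials in the plane is familiar from [KSW, LMNN].

Section 3 reaches a *complex* spectral parameter by averaging over random real perturbations. It uses the fact that determinants are affine under rank-one changes, as in [MSS]. The real determinants are positive, and this makes the logarithm of their average almost convex.

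Section 4 deduces a three-disc inequality in every spectral window where that logarithm is almost affine. Section 5 shows that few windows are needed and combines them.

## 2. Real perturbations

Identify $\mathbb R^2$ with $\mathbb C$ and write $B_R=\{|x|<R\}$. Fix $\delta\in(0,1/20)$ and an integer $n$, and put

$$K=1+\delta,\quad p=\frac2\delta,\quad r=\frac2{1+\delta},\quad \alpha=1-2\delta,\quad \ell=n^{-K},\quad b=n^{2-6\delta}.$$

Note that $1<r<2$ and $1/p=1/r-1/2$. In Sections 2–4, constants depend only on $\delta$, the number $\eta_0=\eta_0(\delta)$ is small, and $n\ge n_0(\delta)$ is large.

In Sections 2 and 3, $A$ is defined on $\mathbb C$, satisfies $\|A-I\|_\infty\le\eta_0$, and equals $I$ outside $\mathcal A=\{1<|x|<8\}$. Put $L=-\operatorname{div}(A\nabla)$.

Tile the plane by squares of side $\ell$, called cells, with one cell $q_0$ centred at $0$. Let $x_q$ be the centre of the cell $q$. Let $\mathcal Q$ be the set of cells meeting $\mathcal A$, so that $\#\mathcal Q\le C\ell^{-2}$. Let $Y$ be the space of $L^r$ functions supported in these cells, and set

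$$|g|_q=\Big(\ell^{-2}\int_q|g|^r\Big)^{1/r},\qquad \|g\|_*=\max_{q\in\mathcal Q}\Big(|g|_q\,\sup_{x\in q}|x|^n\Big).$$

Let $X$ be the space of continuous $\psi\in H^1_{\rm loc}(\mathbb C\setminus\{0\})$ that are $O(|x|^{-n})$ at $0$ and $O(|x|^{-n-1})$ at infinity.

### 2.1 Beltrami equations

Define the real-linear map $M(x)w=(I-A)(I+A)^{-1}\bar w$. Its norm is at most $\eta_0$, and it vanishes off $\mathcal A$. For $f=u+iv$ and a vector field $W$, direct calculation gives

$$\bar\partial f=M\partial f+(I+A)^{-1}W\iff \nabla v=i(A\nabla u-W). \tag{4}$$

In that case $Lu=-\operatorname{div}W$.

Choose $\eta_0$ so that $(1+\eta_0)/(1-\eta_0)\le K$ and $\eta_0\|\mathcal S\|_{L^p\to L^p}\le1/2$, where $\mathcal S$ is the Beurling transform. We use two standard facts; see [AIM].

**(B1)** Let $\mu(x)$ be a measurable field of real-linear maps of norm at most $\eta_0$, vanishing off $\mathcal A$. Let $a\in L^p$ be supported in $\overline B_{10}$. Then the Cauchy transform $\xi$ of $(I-\mu\mathcal S)^{-1}a$ solves $\bar\partial\xi=\mu\partial\xi+a$ and satisfies

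$$\|\xi\|_{C^{1-\delta}(\mathbb C)}\le C_0\|a\|_p.$$

It is holomorphic off $\overline B_{10}$, is $O(1/|x|)$ at infinity, and depends continuously on $(\mu,a)\in L^\infty\times L^p$.

**(B2)** A nonconstant $K$-quasiregular self-map of the sphere is a rational function composed with a $K$-quasiconformal homeomorphism. A $K$-quasiconformal homeomorphism $\Phi$ of $\mathbb C$ with $|x|/2\le|\Phi(x)|\le2|x|$ satisfies

$$C^{-1}|x-y|^K\le|\Phi(x)-\Phi(y)|\le C|x-y|^{1/K}\qquad(x,y\in B_{10}). \tag{5}$$

Call $f=\Phi^{-n}e^s$ a *model function* if $\Phi=xe^\chi$ is a $K$-quasiconformal homeomorphism with $|\chi|\le1/200$, and $\|s\|_{C^{1-\delta}(\mathbb C)}\le C_0n^\alpha$. For large $n$, a model function satisfies

$$e^{-n/100}\le|x^nf(x)|\le e^{n/100}. \tag{6}$$

Since $\alpha\le(1-\delta)/K$, inequality (5) also gives

$$|s(x)-s(y)|\le C\big(n|\Phi(x)-\Phi(y)|\big)^\alpha\qquad(x,y\in B_{10}). \tag{7}$$

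On each cell in $B_{10}$, the oscillation of $\Phi$ is at most $C/n$. Hence $|f|$ is comparable to $|f(x_q)|$ on each $q\in\mathcal Q$.

### 2.2 Transporting a source to the pole

**Lemma 4.** *Let $f$ be a model function. There is a linear map taking each real $g\in Y$ to a vector field $W$ supported in $\overline B_{10}$, such that $\operatorname{div}W=-g$ in $\mathbb C\setminus\{0\}$ and*

$$\|W/f\|_p\le Cn^{-1+3\delta}\max_{q\in\mathcal Q}\frac{|g|_q}{|f(x_q)|}.$$

*Proof.* The construction below is linear in $g$, so assume that the maximum is $1$. Put $m_q=\int_qg$. Then $|m_q|\le\ell^2|f(x_q)|$.

*Mean-zero parts.* Bogovskii's operator on the square gives $W_q\in W_0^{1,r}(q)$ with divergence $-(g-m_q\ell^{-2})1_q$. By the Sobolev inequality,

$$\|W_q\|_p\le C\|g\|_{L^r(q)}\le C\ell^{1+2/p}|f(x_q)|.$$

Summing $p$-th powers gives $\|\sum_qW_q/f\|_p\le C\ell$.

*Means.* The curve $\Phi^{-1}([0,\Phi(x_q)])$ joins $x_q$ to $0$ inside $B_9$. Among the closed cells that meet it, choose a chain from $q$ to $q_0$, without repetitions, in which consecutive cells share a side.

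For adjacent cells $c,c'$, the function $\ell^{-2}(1_c-1_{c'})$ is the divergence of a field supported in their union and bounded by $1/\ell$. Use these fields to move the mass $m_q$ along its chain to $q_0$.

Let $y$ lie in a cell of this chain, and put $e=|\Phi(x_q)-\Phi(y)|$. The point $\Phi(y)$ is within $C/n$ of the segment $[0,\Phi(x_q)]$. Therefore

$$|\Phi(y)|\le|\Phi(x_q)|-e+C/n.$$

Since $1/4\le|\Phi(x_q)|\le10$ and $\alpha<1$, inequalities (5) and (7) give

$$\frac{|f(x_q)|}{|f(y)|}\le C\exp\big(-ne/10+C(ne)^\alpha\big)\le C\exp\big(-cn|x_q-y|^K\big).$$

The sum $W'$ of all the transporting fields thus satisfies

$$\frac{|W'(y)|}{|f(y)|}\le \frac C\ell\sum_q\ell^2\exp\big(-cn|x_q-y|^K\big)\le Cn^{K-2/K}\le Cn^{-1+3\delta}.$$

*The last cell.* On $\mathbb C\setminus\{0\}$, the function $\ell^{-2}1_{q_0}$ is the divergence of a radially directed field supported in $\overline{q_0}$ and bounded by $C/|x|$. Use it to remove the total mass $\sum_q m_q$. For $x\in q_0$ and $q\in\mathcal Q$, (6) gives $|f(x_q)/f(x)|\le(C|x|)^n$. This field therefore contributes at most $C(C\ell)^{n-1}$ to $|W/f|$. ∎

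### 2.3 Solvability

Call $V=\sum_{q\in\mathcal Q}V_q$ *admissible* if each $V_q:C(\bar q)\to L^r(q)$ is a real linear operator of finite rank with

$$|V_q\psi|_q\le b\sup_q|\psi|.$$

**Proposition 5.** *For every admissible $V$ and real $F\in Y$ there is a real $\psi\in X$ such that $L\psi-V\psi=F$ in $\mathbb C\setminus\{0\}$ and*

$$|\psi(x)|\le2e^{n/50}|x|^{-n}\|F\|_*. \tag{8}$$

*When $V=0$, the solution in $X$ is unique.*

*Proof.* First suppose $\|F\|_*\le e^{-n/100}$. We construct a model function whose real part solves the equation.

For $\varphi\in C(\overline B_{10};\mathbb C)$ put

$$f=x^{-n}e^\varphi,\qquad g_\varphi=V(\operatorname{Re}f)+F,\qquad \mu_\varphi w=f^{-1}M(fw).$$

Consider the fields $W$ supported in $\overline B_{10}$ with $x^nW\in L^p$ and $\operatorname{div}W=-g_\varphi$ off $0$. They form a closed affine space. It is nonempty: Lemma 4 for the model function $x^{-n}$ provides a bounded linear solution operator $W^0$.

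Let $W_\varphi$ be the unique element of this space minimising $\|W/f\|_p$. It depends continuously on $\varphi$. Indeed, if $\varphi_j\to\varphi$, then $W_{\varphi_j}+W^0(g_\varphi-g_{\varphi_j})$ is a minimising sequence for $\varphi$, and it converges by uniform convexity of $L^p$.

Let $a_\varphi$ be the radial retraction of $f^{-1}(I+A)^{-1}W_\varphi$ onto the ball $\|a\|_p\le n^\alpha$. Use (B1) to solve

$$\bar\partial\chi=\mu_\varphi\partial\chi+\mu_\varphi(1/x),\qquad \bar\partial s=\mu_\varphi\partial s+a_\varphi. \tag{9}$$

The map $\varphi\mapsto s-n\chi$ is continuous on $C(\overline B_{10};\mathbb C)$, and its range is bounded in $C^{1-\delta}$. By Schauder's theorem it has a fixed point. Extend this fixed point to $\mathbb C$ as $s-n\chi$.

At the fixed point, $|\chi|\le C\eta_0\le1/200$. By (9), the map $\Phi=xe^\chi$ satisfies $|\bar\partial\Phi|\le\eta_0|\partial\Phi|$. Its only pole is a simple one at infinity, so it is a $K$-quasiconformal homeomorphism by (B2). Thus $f=\Phi^{-n}e^s$ is a model function.

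By (6), $|F|_q\le|f(x_q)|$, and hence $|g_\varphi|_q\le Cb|f(x_q)|$. Lemma 4 and minimality give

$$\|f^{-1}(I+A)^{-1}W_\varphi\|_p\le Cb\,n^{-1+3\delta}=Cn^{1-3\delta}<n^\alpha.$$

So the retraction is inactive, and (9) becomes $\bar\partial f=M\partial f+(I+A)^{-1}W_\varphi$. By (4), the function $u_F=\operatorname{Re}f$ solves $Lu_F=Vu_F+F$. It satisfies $|u_F|\le e^{n/100}|x|^{-n}$, and

$$u_F=\operatorname{Re}x^{-n}+O(|x|^{-n-1})\quad\text{at infinity}.$$

Make the same construction with $F=0$ and set $\psi=u_F-u_0\in X$. This proves (8) when $\|F\|_*=e^{-n/100}$. The general case follows by scaling.

For uniqueness, let $\psi\in X$ be real with $L\psi=0$. Its flux around $0$ vanishes, by the decay at infinity. So $\psi$ is the real part of a solution $f$ of (4) with $W=0$ on $\mathbb C\setminus\{0\}$. This $f$ is quasiregular, and it is holomorphic near $0$ and infinity. Its only possible pole is at $0$ and has order at most $n$. After subtracting an imaginary constant, it vanishes to order at least $n+1$ at infinity. By (B2), $f=0$. ∎

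## 3. A complex spectral parameter

### 3.1 Determinants

Let $G:Y\to X$ be the solution operator for $V=0$, extended complex-linearly. For a finite-rank $V$, possibly complex, put

$$d(V)=\det(I-VG),\qquad J(V)=\operatorname{adj}(I-VG),$$

so that $(I-VG)J(V)=d(V)I$. By Cramer's rule, both $d$ and $J$ are affine along every rank-one direction in $V$.

Let $V$ be admissible. Proposition 5 shows that $I-VG$ is onto: if $L\psi-V\psi=F$, then $g=L\psi\in Y$ satisfies $\psi=Gg$ and $(I-VG)g=F$. Since $VG$ has finite rank, $I-VG$ is invertible.

The same applies to $tV$ for $0\le t\le1$, and $d(0)=1$. Consequently, for every admissible $V$ and every complex $F\in Y$,

$$d(V)>0,\qquad |GJ(V)F(x)|\le4\,d(V)\,e^{n/50}|x|^{-n}\|F\|_*. \tag{10}$$

### 3.2 Reduction to rank-one operators

Let $0\le\rho\le1$ vanish off $\mathcal A$. On each $q\in\mathcal Q$, let $\mathcal R$ be the inverse of $L$ with Dirichlet conditions on $\partial q$. Let $P\psi$ be the solution of $L(P\psi)=0$ in $q$ with the boundary values of $\psi$.

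The energy estimate and scaling give $|\mathcal Rg|_q\le C\ell^2|g|_q$. By the maximum principle, $P$ extends to a contraction from $C(\bar q)$ to $L^\infty(q)$. For $|z|\le b$ define, cell by cell,

$$E(z)=z(I-z\rho\mathcal R)^{-1}\rho P.$$

Since $b\ell^2\to0$, the inverse has norm at most $2$ on each $L^r(q)$.

If $\psi\in X$ and $L\psi\in Y$, then $\psi=P\psi+\mathcal RL\psi$ on each cell. Hence

$$(L-z\rho)\psi=(I-z\rho\mathcal R)(L-E(z))\psi. \tag{11}$$

**Lemma 6.** *There is a constant $C_1\ge1$ such that, on each cell $q\in\mathcal Q$ and for $|z|\le b/C_1$,*

$$E(z)=\sum_{i\ge1}\pi_i\,c_i(z)\,V_i,\qquad c_i(z)=(C_1z/b)^{m_i}.$$

*Here $(\pi_i)$ is a probability vector and the $m_i\ge1$ are integers. Each $V_i$ is real, has rank at most one, and satisfies $|V_i\psi|_q\le b\sup_q|\psi|$.*

*Proof.* Rescale $q$ to the unit square. Take a Whitney decomposition into squares $Q$ with $4Q\subset q$. Let $\mathcal H(O)$ be the space of $L^2$ solutions of $Lu=0$ in $O$, with normalised Lebesgue measure.

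The restriction maps $\mathcal H(4Q)\to\mathcal H(2Q)\to L^2(Q)$ are each bounded into $L^\infty$, by the local boundedness of solutions. Each is therefore Hilbert–Schmidt with norm at most $C$. Their composition has trace norm at most $C$.

Its singular value expansion writes $1_QP:C(\bar q)\to L^r(q)$ as a sum of real rank-one operators whose norms add up to at most $C|Q|^{1/r}$. There are $O(2^j)$ Whitney squares of side $2^{-j}$, and $r<2$. So $\sum_Q|Q|^{1/r}<\infty$.

Scaling back, we obtain

$$P=\sum_j\pi_j'\,h_j\otimes\xi_j,\qquad |h_j|_q\le C_2,\qquad \|\xi_j\|_{C(\bar q)^*}\le1,$$

with $(\pi'_j)$ a probability vector. Enlarge $C_2\ge1$ so that also $\|\mathcal R\|\le C_2\ell^2$.

Now expand $E(z)=\sum_{m\ge1}z^m(\rho\mathcal R)^{m-1}\rho P$. Take $C_1=2C_2$ and, for $i=(m,j)$,

$$m_i=m,\qquad \pi_i=2^{-m}\pi'_j,\qquad V_i=(b/C_2)^m\big((\rho\mathcal R)^{m-1}\rho h_j\big)\otimes\xi_j.$$

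The norm of $V_i$ is at most $b(b\ell^2)^{m-1}\le b$. ∎

### 3.3 The averaging identity

Independently for each cell $q\in\mathcal Q$, choose:

* an integer $k\ge1$, with probability $2^{-k}$;
* independent indices $i_1,\dots,i_k$ with law $\pi$;
* independent uniform signs $\sigma_1,\dots,\sigma_k$.

Put

$$\mathbf V_q=\frac1k\sum_{a=1}^k\sigma_aV_{i_a},\qquad w_q(z)=1+\frac{(2k)^k}{k!}\prod_{a=1}^k\sigma_ac_{i_a}(z).$$

Let $\mathbf V=\sum_q\mathbf V_q$ and $w=\prod_qw_q$. Every value of $\mathbf V$ is admissible. Since $(2k)^k/k!\le6^k$,

$$|w_q(z)-1|\le\tfrac12\qquad\text{for }|z|\le b/(12C_1). \tag{12}$$

For these $z$ define

$$D(z)=\mathbb E\big[w(z)\,d(\mathbf V)\big],\qquad N(z)=G\,\mathbb E\big[w(z)\,J(\mathbf V)\big].$$

These expectations converge absolutely. Indeed, $\mathbf V$ is a combination of uniformly bounded rank-one operators, with coefficients of total absolute value $\#\mathcal Q$. Expansion in principal minors and Hadamard's inequality give $d(\mathbf V)\le\sum_jC_n^jj^{j/2}/j!<\infty$, with $C_n$ independent of the random choices. Then $J(\mathbf V)=d(\mathbf V)I+\mathbf VGJ(\mathbf V)$ is uniformly bounded by (10). In particular, $D$ and $N$ are holomorphic.

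**Lemma 7.** *For $|z|\le b/(12C_1)$ we have $(L-E(z))N(z)=D(z)I$ on $Y$.*

*Proof.* First replace $c_i$ by zero for $i>i_0$ in every cell, so that $E(z)$ has finite rank. Let $h$ denote either $d$ or $J$. Fix one cell $q$ and a finite-rank operator $V^0$ acting on the other cells.

Write $h_{i_1\dots i_k}$ for the mixed derivative of $h$ at $V^0$ in the directions $V_{i_1},\dots,V_{i_k}$. Since $h$ is affine in each of these directions, averaging over the signs gives

$$\mathbb E_\sigma\, h(V^0+\mathbf V_q)=h(V^0),\qquad \mathbb E_\sigma\big[\sigma_1\cdots\sigma_k\,h(V^0+\mathbf V_q)\big]=k^{-k}h_{i_1\dots i_k}.$$

Averaging over all the choices in $q$ therefore gives

$$\mathbb E_q\big[w_q\,h(V^0+\mathbf V_q)\big]=h(V^0)+\sum_{k\ge1}\frac1{k!}\sum_{i_1,\dots,i_k}h_{i_1\dots i_k}\prod_{a=1}^k\pi_{i_a}c_{i_a}.$$

By Taylor's formula for a polynomial, the right side is $h(V^0+\sum_i\pi_ic_iV_i)$.

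Doing this for one cell after another gives $\mathbb E[w\,h(\mathbf V)]=h(E(z))$. Hence

$$(I-E(z)G)\,\mathbb E[wJ(\mathbf V)]=\mathbb E[w\,d(\mathbf V)]\,I.$$

Let $i_0\to\infty$. The truncated operators converge to $E(z)$ in norm. The weights converge pointwise and satisfy (12). Dominated convergence finishes the proof. ∎

### 3.4 Almost convexity

Let $1\le\lambda\le n^{2-7\delta}$, so that $\lambda/b\le n^{-\delta}$. By (12), the function $\Lambda=\sum_q\log w_q$ is holomorphic, and it is real on the real axis. On $|z|\le3\lambda$, Cauchy's estimates give

$$|\Lambda'|\le C\ell^{-2}b^{-1}\le n^{9\delta},\qquad |\Lambda''|\le C\ell^{-2}b^{-2}\le\beta:=n^{9\delta}/\lambda.$$

Since $\Lambda'$ is real on the real axis, it follows that

$$|w(t+i\tau)|\le w(t)\,e^{\beta\tau^2/2}\qquad(|t+i\tau|\le3\lambda). \tag{13}$$

For real $t$, positivity of $d(\mathbf V)$ makes $w(t)d(\mathbf V)/D(t)$ a probability density. Write $\mathbb E_t$ and $\operatorname{Var}_t$ for its mean and variance. Then

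$$(\log D)'=\mathbb E_t\Lambda',\qquad(\log D)''=\mathbb E_t\Lambda''+\operatorname{Var}_t\Lambda'\ge-\beta.$$

The function $\gamma=(\log D)''+2\beta$ on $[-3\lambda,3\lambda]$ therefore satisfies

$$\gamma\ge\max\big(\beta,\,|(\log D)''|\big),\qquad\int_{-3\lambda}^{3\lambda}\gamma\le14\,n^{9\delta}. \tag{14}$$

## 4. A three-disc inequality in a spectral window

Now let $A$ and $\rho$ be given on $B_9$, with $\|A-I\|_\infty\le\eta_0$ and $0\le\rho\le1$. Fix $t_0\in\mathbb R$ and $R>0$. Consider finite families $v=(v_k)$ in $H^1(B_9)$ with

$$-\operatorname{div}(A\nabla v_k)=t_k\rho v_k\ \text{ in }B_9,\qquad t_k\in[t_0-R,t_0+R].$$

Put

$$v^{(j)}=\sum_k\Big(\frac{t_k-t_0}R\Big)^jv_k,\qquad [v]_O=\sup_{j\ge0}\|v^{(j)}\|_{L^2(O)}.$$

For a function $h$ of the spectral parameter, let $hv$ be the family $(h(t_k)v_k)$.

**Proposition 8.** *Let $n\ge n_0$ and $1\le\lambda\le n^{2-7\delta}$. There is a function $\gamma\ge0$ on $[-3\lambda,3\lambda]$, with integral at most $14n^{9\delta}$, such that the following holds. Suppose that*

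$$\mathcal I=[t_0-2R,t_0+2R]\subset[-3\lambda,3\lambda],\qquad |\mathcal I|\int_{\mathcal I}\gamma\le n/100.$$

*Then there is a function $\widetilde D$, holomorphic on $|z-t_0|\le2R$, with $|\widetilde D|\le e^{n/50}$ there and $\widetilde D\ge e^{-n/100}$ on $\mathcal I$, such that every family $v$ as above satisfies*

$$[\widetilde Dv]_{B_5}\le e^{4n}[v]_{B_3}+e^{-n/10}[v]_{B_9}. \tag{15}$$

*Proof.* Apply Section 3 after replacing $A$ by $I$ and $\rho$ by $0$ outside $\mathcal A$. Take $\gamma$ from (14).

Let $l$ be the affine function tangent to $\log D$ at $t_0$, and set $\widetilde D=e^{-l}D$. By (14),

$$|\log D-l|\le n/100\ \text{ on }\mathcal I,\qquad \beta|\mathcal I|^2\le n/100.$$

Together with (13), this gives

$$|e^{-l(z)}|\;\mathbb E\big[|w(z)|\,d(\mathbf V)\big]\le e^{n/50}\qquad(|z-t_0|\le2R). \tag{16}$$

Both bounds on $\widetilde D$ follow. Expanding $\widetilde D$ in powers of $(z-t_0)/R$ also gives, for every $O$,

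$$[\widetilde Dv]_O\le2e^{n/50}[v]_O. \tag{17}$$

It remains to estimate $\widetilde Dv$ on $\{3\le|x|\le5\}$. Let $F$ be supported there with $\|F\|_2=1$. Then $\|F\|_*\le C\ell^{-1}5^n$. Put

$$\psi_z=e^{-l(z)}N(z)(I-z\rho\mathcal R)^{-1}F.$$

By Lemma 7 and (11), $(L-z\rho)\psi_z=\widetilde D(z)F$. By (10) and (16),

$$|\psi_z(x)|\le C\ell^{-1}e^{n/25}(5/|x|)^n\qquad(|z-t_0|\le2R).$$

Apply Caccioppoli's inequality on $\{1/2<|x|<3\}$ and on $\{6<|x|<9\}$, where $F=0$. Since $\log(6/5)-1/25>0.14$, for large $n$ we get

$$\|\psi_z\|_{H^1(1<|x|<2)}\le e^{3n},\qquad\|\psi_z\|_{H^1(7<|x|<8)}\le e^{-n/8}. \tag{18}$$

Write $\psi_z=\sum_j\psi^{(j)}\big((z-t_0)/R\big)^j$. By Cauchy's estimates, $\psi^{(j)}$ satisfies (18) with an extra factor $2^{-j}$.

Choose $\zeta\in C_c^\infty(\mathcal A)$ equal to $1$ on $\{2\le|x|\le7\}$. Test the equation for $\psi_{t_k}$ with $\zeta v_k$, test the equation for $v_k$ with $\zeta\psi_{t_k}$, and subtract. The result is

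$$\widetilde D(t_k)\int Fv_k=\int A\nabla\zeta\cdot\big(v_k\nabla\psi_{t_k}-\psi_{t_k}\nabla v_k\big).$$

Multiply by $((t_k-t_0)/R)^m$ and sum over $k$:

$$\int F\,(\widetilde Dv)^{(m)}=\sum_{j\ge0}\int A\nabla\zeta\cdot\big(v^{(m+j)}\nabla\psi^{(j)}-\psi^{(j)}\nabla v^{(m+j)}\big). \tag{19}$$

With the original coefficients on $B_9$, we have $-\operatorname{div}(A\nabla v^{(j)})=\rho\,(t_0v^{(j)}+Rv^{(j+1)})$. So Caccioppoli's inequality gives

$$\|v^{(j)}\|_{H^1(B_2)}\le C\lambda[v]_{B_3},\qquad\|v^{(j)}\|_{H^1(B_8)}\le C\lambda[v]_{B_9}.$$

Thus (19) is bounded by $C\lambda\big(e^{3n}[v]_{B_3}+e^{-n/8}[v]_{B_9}\big)$. Take the supremum over $F$ and $m$, and add (17) for $O=B_3$. Since $\lambda\le n^2$, this proves (15) for large $n$. ∎

## 5. Proof of Theorem 1

Choose $\delta$ so small that

$$\theta_\delta:=\frac12+\frac{1+9\delta}{4-14\delta}<\theta,$$

and put $\eta=\eta_0(\delta)/2$. Fix a disc $\omega'$ with closure in $\omega$. Constants may now depend on $\theta,\Omega,\omega,\kappa,r_0$. Since the spaces $\mathcal E_\lambda$ increase with $\lambda$, it is enough to treat large $\lambda$.

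### 5.1 Charts

We use charts $\Theta:B_9\to\overline\Omega$ in which the eigenfunctions of $H$ satisfy an equation of the type in Section 4, with the same eigenvalues.

At an interior point, make a linear change of variables taking $A_0$ to $I$. Then rescale a small disc to $B_9$. If the disc is small enough, the new density is at most $1$.

At a boundary point $x_0$, make the same linear change and then a rotation. The boundary becomes a $C^1$ graph with slope zero at $x_0$. Flatten this graph. In a small neighbourhood the new matrix is within $2\eta=\eta_0$ of $I$.

As in [EV], extend the eigenfunctions across the boundary, oddly in the Dirichlet case and evenly in the Neumann case. Extend $\rho$ evenly, and extend $A$ by conjugating with the reflection. The extended functions are weak solutions, and the bound on $A-I$ is preserved.

Rescale and translate so that the boundary line is $\{x_2=-4\}$ and $x_0$ corresponds to $(0,-4)$. The chart $\Theta$ folds the part below this line back into $\overline\Omega$. Then $\Theta(B_3)$ is relatively compact in $\Omega$, and $\Theta(B_5)$ contains a neighbourhood of $x_0$ in $\overline\Omega$.

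There is a finite sequence of charts $\Theta_1,\dots,\Theta_{j_*}$ such that the sets $O_0=\omega'$ and $O_j=O_{j-1}\cup\Theta_j(B_5)$ satisfy

$$\Theta_j(B_3)\subset O_{j-1},\qquad O_{j_*}\supset\Omega.$$

To see this, first cover a neighbourhood of $\partial\Omega$ by finitely many sets $\Theta(B_5)$ from boundary charts. The corresponding sets $\Theta(B_3)$, together with the uncovered part of $\Omega$, lie in a fixed compact subset of $\Omega$.

The ellipses of the interior charts have bounded eccentricity. So a bounded number of concentric interior charts passes from any sufficiently small disc to its double. Chains of such discs, starting in $\omega'$, cover the compact subset. The boundary charts come last. The number of charts and their distortions are bounded in terms of the stated parameters.

### 5.2 The inequality in one window

Put

$$n=\lceil\lambda^{1/(2-7\delta)}\rceil,\qquad n_j=300^{\,j_*-j}\,n.$$

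Apply Proposition 8 in the chart $\Theta_j$ with parameter $n_j$, and let $\gamma_j$ be the resulting function. Put $\Gamma=\sum_j\gamma_j$. Then $\int\Gamma\le Cn^{9\delta}$.

Call an interval $\mathcal I\subset[-3\lambda,3\lambda]$ *good* if $|\mathcal I|\int_{\mathcal I}\Gamma\le n/100$.

**Lemma 9.** *Let $[t_0-2R,t_0+2R]$ be good, and put $S=(H-t_0)/R$. If $v$ has spectral support in $[t_0-R,t_0+R]$, then*

$$\|v\|\le e^{6n_1}\sup_{m\ge0}\|S^mv\|_{\omega'}.$$

*Proof.* Assume $v\ne0$. Write $[v]_O=\sup_m\|S^mv\|_O$, so that $[v]_\Omega=\|v\|$. Let $\widetilde D_j$ be the function given by Proposition 8 in the $j$-th chart. Define

$$v_0=v,\qquad v_j=\widetilde D_j(H)v_{j-1},\qquad\varepsilon_j=[v_j]_{O_j}/\|v_j\|.$$

Use (15) on $\Theta_j(B_5)$ and the Taylor estimate (17) on $O_{j-1}$. Also use $\|v_j\|\ge e^{-n_j/100}\|v_{j-1}\|$. For large $\lambda$ the constants from the charts are absorbed, and we get

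$$\varepsilon_j\le e^{n_j/100}\big(e^{5n_j}\varepsilon_{j-1}+e^{-n_j/20}\big).$$

If $\varepsilon_{j-1}\le e^{-6n_j}$, it follows that

$$\varepsilon_j\le2e^{-n_j/25}\le e^{-n_j/50}=e^{-6n_{j+1}}.$$

Thus $\varepsilon_0\le e^{-6n_1}$ would imply $\varepsilon_{j_*}<1$. But $\varepsilon_{j_*}=1$. ∎

### 5.3 Counting the windows

Divide $[0,\lambda]$ into equal intervals of length $l_0$ comparable to $(\lambda n^{1-9\delta})^{1/2}$. Since $l_0=o(\lambda)$, their concentric 16-fold dilates lie in $[-3\lambda,3\lambda]$. Bisect every interval whose 16-fold dilate is not good, and repeat.

If an interval of length $l$ is bisected, the integral of $\Gamma$ over its dilate exceeds $n/(1600\,l)$. Dilates of a given length have bounded overlap. Hence at most $Cl\,n^{9\delta-1}$ intervals of length $l$ are bisected. In particular, none of length less than $cn^{1-9\delta}$ is bisected.

Summing over the dyadic lengths $l\le l_0$, we obtain a partition of $[0,\lambda]$ into intervals $I_1,\dots,I_m$ with

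$$m\le C(\lambda n^{9\delta-1})^{1/2}. \tag{20}$$

Each $16I_i$ is good, and each length $l_i=|I_i|$ is at least $1$. Let $t_i$ be the centre of $I_i$.

### 5.4 Combining the windows

Let $u\in\mathcal E_\lambda$ and $k=10n_1$. Put

$$Q_i(t)=\Big(1+\frac{(t-t_i)^2}{l_i^2}\Big)^k,\qquad U=\prod_{i=1}^mQ_i(H)\,u.$$

Then $\|U\|\ge\|u\|$. Choose $i$ with $\|1_{I_i}(H)U\|\ge m^{-1/2}\|U\|$, and set

$$S=\frac{H-t_i}{4l_i},\qquad u_1=(1+16S^2)^{-k}U=\prod_{j\ne i}Q_j(H)\,u,\qquad v=1_{[-1/2,1/2]}(S)\,u_1.$$

Since $Q_i\le2^k$ on $I_i$,

$$\|u\|\le\|U\|\le2^k\sqrt m\,\|v\|. \tag{21}$$

For $0\le j\le2k$, the spectral theorem gives

$$\|S^j(u_1-v)\|\le\sup_{|s|\ge1/2}|s|^j(4|s|)^{-2k}\,\|U\|\le2^{-2k}\|U\|\le2^{-k}\sqrt m\,\|v\|.$$

For $j>2k$ we have $\|S^jv\|\le2^{-2k}\|v\|$. Lemma 9 with $R=4l_i$ therefore gives

$$\|v\|\le e^{6n_1}\Big(\max_{j\le2k}\|S^ju_1\|_{\omega'}+2^{-k}\sqrt m\,\|v\|\Big).$$

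The last term can be absorbed, because $10\log2>6$ and $m\le\lambda\le n^2$.

For $j\le2k$, the vector $S^ju_1$ is a polynomial in $H$ applied to $u$. By (20), its degree is at most $2km\le C(\lambda n^{1+9\delta})^{1/2}\le C\lambda^{\theta_\delta}$. Since all $l_j\ge1$, the sum of the absolute values of its coefficients is at most $(C\lambda)^{2km}$. Together with (21), this yields an integer $m_*\le C\lambda^{\theta_\delta}$ such that

$$\|u\|\le(C\lambda)^{m_*}\max_{0\le j\le m_*}\|H^ju\|_{\omega'}. \tag{22}$$

### 5.5 Removing the powers of $H$

The next lemma holds in every dimension and uses only (1).

**Lemma 10.** *Let $\omega'$ be open with closure in $\omega$. There are $C>0$ and $\nu\in(0,1)$ such that*

$$\|H^ju\|_{\omega'}\le(2j)!\,C^je^{\sqrt\lambda}\,\|u\|_\omega^\nu\,\|u\|^{1-\nu}\qquad(u\in\mathcal E_\lambda,\ j\ge0).$$

*Proof.* Consider the entire $L^2(\omega')$-valued function $\Psi(t)=1_{\omega'}\cos(t\sqrt H)u$.

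By the usual energy estimate, which needs no regularity of the coefficients, waves for $H$ travel with speed at most $\kappa$. So there is $t_*\in(0,1]$ such that $\Psi(t)=1_{\omega'}\cos(t\sqrt H)1_\omega u$ for real $|t|\le t_*$. Hence $\|\Psi\|\le\|u\|_\omega$ on this segment. On the complex disc $|t|\le t_*$ we have $\|\Psi\|\le e^{\sqrt\lambda}\|u\|$.

The two-constants theorem on each half-disc gives, with an absolute $\nu\in(0,1)$,

$$\|\Psi(t)\|\le\|u\|_\omega^\nu\big(e^{\sqrt\lambda}\|u\|\big)^{1-\nu}\qquad(|t|\le t_*/2).$$

Now apply Cauchy's estimate to $\Psi^{(2j)}(0)=(-1)^j1_{\omega'}H^ju$. ∎

Inserting Lemma 10 into (22) gives

$$\|u\|\le\exp\big(C\lambda^{\theta_\delta}\log\lambda\big)\,\|u\|_\omega^\nu\,\|u\|^{1-\nu}.$$

Since $\theta_\delta<\theta$, inequality (3) follows. This proves Theorem 1, and with it Corollary 2. ∎

## 6. Proof of Theorem 3

Fix a ball $\omega'$ with closure in $\omega$. We use the global Carleman estimate of Fursikov–Imanuvilov type for the Laplacian; see [FI, LLR]. It provides a bounded smooth weight $\phi$ and constants $C,\tau_0$, depending only on $\Omega$ and $\omega'$, such that

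$$\tau^3\int_\Omega e^{2\tau\phi}|v|^2\le C\int_\Omega e^{2\tau\phi}|\Delta v|^2+C\tau^3\int_{\omega'}e^{2\tau\phi}|v|^2$$

for all $\tau\ge\tau_0$ and $v\in H^2(\Omega)\cap H_0^1(\Omega)$.

For $u\in\mathcal E_\lambda$ put $v_j=(H/2\lambda)^ju$. These functions lie in $H^2\cap H_0^1$ and satisfy

$$\Delta v_j=-2\lambda\rho\,v_{j+1},\qquad\|v_j\|\le2^{-j}\|u\|.$$

Apply the Carleman estimate to every $v_j$ and sum over $j\ge0$. With $\tau=C'\lambda^{2/3}$ and $C'$ large, the terms containing $\Delta v_j$ are absorbed by the left side. This leaves

$$\|u\|^2\le e^{C\lambda^{2/3}}\sum_{j\ge0}\|v_j\|_{\omega'}^2.$$

For $C''$ large, the terms with $j>C''\lambda^{2/3}$ contribute at most $\|u\|^2/2$. Applying Lemma 10 to the remaining terms gives the stated inequality. Null controllability follows as for Corollary 2. ∎
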